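\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Sh}{\operatorname{Sh}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\title{The Optimal Exponent for Intercepts of a Cartesian Grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every finite $A\subset\C$ with $|A|\geq 2$ and every $\epsilon>0$,
\[
\left|\left\{\frac{ad-bc}{a-c}: a,b,c,d\in A,\ a\neq c\right\}\right|\gg_\epsilon |A|^{3-\epsilon}.
\]
The exponent $3$ is best possible. The previous record was $2+\frac1{14}$, due to Roche-Newton and Warren. The same bound holds for the number of points in which the lines spanned by $A\times A$ cross any fixed affine line. The proof combines the product formula with an entropy argument and a random walk.
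\end{abstract}

\section{Introduction}

This paper is about the points in which the lines spanned by a Cartesian product cross a fixed line. The basic example is
\[
Q(A):=\left\{\frac{ad-bc}{a-c}: a,b,c,d\in A,\ a\neq c\right\},
\]
the set of $y$-intercepts of the non-vertical lines spanned by $A\times A$. When $A=\{1,\dots,n\}$ there are $O(n^2)$ numerators and $O(n)$ denominators, so that\footnote{We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $|X|\leq CY$ for a constant $C$, with subscripts indicating dependence on parameters. Logarithms are natural and $H$ is Shannon entropy. For discrete random variables, $\PP(X\mid Y)$ is the conditional probability of the value taken by $X$, so that $H(X\mid Y)=-\E\log\PP(X\mid Y)$.} $|Q(A)|\ll|A|^3$.

In the other direction, Murphy, Roche-Newton and Shkredov \cite{MRNS} proved that $|Q(A)|\gg|A|^2$ for real $A$. Roche-Newton and Warren \cite{RNW} obtained
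\begin{equation}\label{old}
|Q(A)|\gg|A|^{2+1/14}
\end{equation}
by combining an incidence theorem of Rudnev and Shkredov \cite{RuSh} with a bound for energy in the affine group. As far as we know, \eqref{old} has not been improved since. We show that the correct exponent is $3$. Our main tool is the following estimate for families of M\"obius maps.

\begin{Theorem}\label{entropy}
Let $\epsilon>0$ and let $N$ be sufficiently large in terms of $\epsilon$. Let $A\subset\C$ with $2\leq|A|\leq N$. For each $p\in A$, let $\Phi_p$ be a non-empty family of at most $N$ maps, repetitions allowed, of the form
\[
x\mapsto \beta+\frac{\alpha}{x-p},\qquad \alpha\neq0.
\]
Choose a pair $(p,x)$ of distinct elements of $A$ uniformly at random, then choose $\phi\in\Phi_p$ uniformly, and put $y=\phi(x)$.
\begin{enumerate}
\item[\rm(I)] We have $H(x\mid p,y)\leq\epsilon\log N$.
\item[\rm(II)] If all of the maps have $\beta=0$, then $H(p\mid x,y)\leq\epsilon\log N$.
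\end{enumerate}
\end{Theorem}

The idea is that $y$ should be large at exactly those places of a number field where $x$ is close to $p$, and that these places nearly determine either point from the other. We take the framework from OpenAI's proof of the weak pinned distance theorem \cite{OAI}. That paper is the source of the additive identity \eqref{additive}, of the use of an extremal configuration to control small cells, and of the variance computation in Lemma \ref{equi}. See also Lu \cite{Lu} for the product formula in the dot product problem, to which part (II) is related.

The difficulty in our setting is that $\alpha$ and $\beta$ are arbitrary and could hide the pole. We overcome it with a localisation lemma and a random walk. The extremal entropy functional is in the spirit of \cite{GGMT}, and the use of walks on small-set expanders is in the spirit of \cite{ABS}.

\subsection{Applications to Expanders and Shadows}

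Our main result improves \eqref{old} to the optimal exponent, and it does so with one variable held fixed.

\begin{Theorem}\label{expander}
Let $\epsilon>0$, and let $A\subset\C$ be finite with $|A|\geq2$. Then there is an $a\in A$ such that
\[
|Q(A)|\geq\left|\left\{\frac{ad-bc}{a-c}: b,c,d\in A,\ c\neq a\right\}\right|\gg_\epsilon|A|^{3-\epsilon}.
\]
\end{Theorem}

More generally, the \emph{shadow} $\Sh(P,l)$ of a point set $P$ on an affine line $l$ is the set of points where $l$ meets a line other than $l$ spanned by $P$. For a Cartesian product $P$ with sides of comparable size, Roche-Newton and Warren bounded from below the larger of the shadows on certain pairs of lines. They suggested that a single affine line should already satisfy $|\Sh(P,l)|\gg|P|^{1+c}$. Petridis, Roche-Newton, Rudnev and Warren \cite{PRRW} proved that $|\Sh(A\times A,l)|\gg|A|^{2+1/14}$ for real $A$, provided that $l$ is not $y=x$ and does not have slope $-1$. The next theorem confirms the suggestion in general.

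\begin{Theorem}\label{shadows}
Let $\epsilon>0$, let $P=A\times B\subset\C^2$ be finite, and suppose that $m=\min\{|A|,|B|\}\geq2$.
\begin{enumerate}
\item[\rm(i)] If $l$ is neither horizontal nor vertical, then $|\Sh(P,l)|\gg_\epsilon m|P|^{1-\epsilon}$.
\item[\rm(ii)] If $l_1$ is vertical and $l_2$ is horizontal, then $\max_i|\Sh(P,l_i)|\gg_\epsilon m|P|^{1-\epsilon}$.
\item[\rm(iii)] Every affine line $l$ satisfies $|\Sh(P,l)|\gg_\epsilon m^{1/2}|P|^{1-\epsilon}$.
\end{enumerate}
In particular, $|\Sh(A\times A,l)|\gg_\epsilon|A|^{3-\epsilon}$ for every affine line $l$.
\end{Theorem}

When $|A|=|B|$, the integer grid shows that the exponents in (i) and (ii) are optimal. We do not know whether $m^{1/2}$ can be replaced by $m$ in (iii). We also expect that $|Q(A)|\gg|A|^3$, but we have not been able to remove the $\epsilon$, and we obtain no explicit dependence on it.

\subsection{Structure of this paper}
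Section \ref{sec:cells} sets up heights and cells, and Section \ref{sec:expand} contains the localisation lemma. Theorem \ref{entropy} is proved in Section \ref{sec:entropy}. Theorems \ref{expander} and \ref{shadows} are deduced in Section \ref{sec:shadows}, which uses only the statement of Theorem \ref{entropy}.

\section{Heights and Cells}\label{sec:cells}

Let $K$ be a number field containing $\sqrt{-1}$. At each place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\Q$. \emph{Every sum $\sum_v$ is weighted by $[K_v:\Q_v]/[K:\Q]$.} Put $\iota_v=1$ if $v$ is archimedean and $\iota_v=0$ otherwise, so that $\sum_v\iota_v=1$. For $z\in K^*$ we have the product formula $\sum_v\log|z|_v=0$, and the height of $z$ is $h(z)=\frac12\sum_v\big|\log|z|_v\big|$. Recall that $h(zz')\leq h(z)+h(z')$ and $h(z\pm z')\leq h(z)+h(z')+\log2$.

If $v$ is archimedean, let $\mathbb H_v$ be hyperbolic $3$-space. Otherwise let it be the Bruhat--Tits tree of $K_v$ \cite[Chapter II]{Se}, with edges of length $-\log|\varpi|_v$ for a uniformiser $\varpi$. In both cases $\mathrm{PGL}_2(K_v)$ acts by isometries, and the boundary is the projective line over $K_v$.

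A \emph{wall} is a hyperbolic plane or an edge of the tree. It cuts the boundary into two sides. There is an invariant measure $\mu_v$ on walls such that the distance between two points (vertices, in the tree) is the measure of the walls separating them. In the tree, the measure of an edge is its length. In hyperbolic space this is Crofton's formula \cite{Ro}: in the Klein model, the planes $\langle\cdot,\omega\rangle=t$ with $0<t<1$ carry the measure $4(1-t^2)^{-2}\,dt\,d\omega$, where $d\omega$ is the uniform probability measure on the sphere.

Fix a base point $o\in\mathbb H_v$, which in the tree is a vertex. The \emph{cell} $D$ of a wall is the side facing away from $o$. The \emph{overlap} of distinct $z,z'\in K$ is
\[
w_v(z,z')=\mu_v\{D: z,z'\in D\}.
\]
This is their Gromov product at $o$, so that
\begin{equation}\label{local}
w_v(z,z')=s_v(z)+s_v(z')-\log|z-z'|_v
\end{equation}
for some function $s_v$. For the standard base point, $s_v(z)$ is $\log\max\{1,|z|_v\}$ in the tree and $\frac12\log(1+|z|_v^2)$ in hyperbolic space. Any other base point is the image of this one under an affine map.

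In the tree, the \emph{depth} $\dep D$ of a cell is the distance from $o$ to the far end of its edge. In hyperbolic space, put $o$ at the centre of the Klein model and let $\dep D=-\frac12\log(1-t^2)$. Here $e^{-w_v}$ is half the Euclidean distance on the unit sphere, and $D$ is a cap of diameter $2\sqrt{1-t^2}$ and relative area $(1-t)/2$. In both cases, direct calculation gives
\begin{equation}\label{depth}
z,z'\in D\ \Rightarrow\ \dep D\leq w_v(z,z'),\qquad
\mu_v\{D\ni z:\dep D\leq R\}\leq2(R+\iota_v)\quad(R\geq0).
\end{equation}

Now let $A\subset K$ have $n\geq5$ elements, and let $\nu$ be the uniform probability measure on $A$. Choose each base point so that
\begin{equation}\label{centre}
\nu(D)\leq3/4\quad\text{for every cell }D.
\end{equation}
In the tree a median vertex has this property. In the Klein model we use a centrepoint \cite[Section 1.4]{Ma}, that is, a point such that each closed half-space containing it contains at least $n/4$ points of $A$. It lies in the open ball because $n\geq5$. At all but finitely many places the elements of $A$ are integral and have distinct residues. There we use the standard base point, and $s_v$ and $w_v$ vanish on $A$.

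We identify a cell with its intersection with $A$. Integrals $\int_v$ are taken with respect to $\mu_v$ over the cells containing at least two points of $A$, and these cells have finite total measure. Let $\bar w_v(z)$ be the mean of $w_v(z,z')$ over $z'\in A\setminus\{z\}$, and let $W_v$ be the mean of $\bar w_v$. \emph{Omitting the subscript $v$ from $s_v$, $w_v$, $W_v$ or $\int_v$ means summing over all places.} We have
\begin{equation}\label{Wv}
\iota_v\ll W_v\leq\int_v\nu(D)^2\leq2W_v.
\end{equation}
The first inequality follows from Jensen's inequality, since $n$ points on the unit sphere have mean squared distance at most $2n/(n-1)$. In particular $W>0$. The product formula turns \eqref{local} into
\begin{equation}\label{additive}
w(z,z')=s(z)+s(z')\qquad(z\neq z').
\end{equation}
Thus $s$ has mean $W/2$ on $A$. Summing $s(z)+s(z')\geq0$ over $z'\neq z$ gives $(n-2)s(z)\geq-nW/2$, and so $s\geq-W$ on $A$.

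We also need a simple form of the gap principle for the unit equation; compare \cite{BS}.

\begin{Lemma}\label{three}
Let $\xi_1,\xi_2,\xi_3\in K\setminus\{0,1\}$ be distinct. If all of the ratios $\xi_i/\xi_j$ and $(1-\xi_i)/(1-\xi_j)$ have height at most $\theta$, then $1+h(\xi_1)\ll\theta$, with an absolute implied constant.
\end{Lemma}

\begin{proof}
If $u=\xi_2/\xi_1$ and $u'=(1-\xi_2)/(1-\xi_1)$, then $\xi_1=(1-u')/(u-u')$. By symmetry $h(\xi_i)\ll1+\theta$ for each $i$, so it remains to show that $\theta\gg1$. If $\theta\leq1$, then the numbers $\xi_i$, $1-\xi_i$ and $\xi_i-\xi_j$ with $i\neq j$ have bounded height. By Markov's inequality there is an archimedean place at which all of them have absolute value in a fixed interval $[1/C,C]$, while the ratios have absolute value $1+O(\theta)$. If $\theta$ could be arbitrarily small, compactness would give three distinct points common to a circle centred at $0$ and a circle centred at $1$.
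\end{proof}

\section{Expanding Pairs}\label{sec:expand}

Let $0<\kappa\leq1/2$. A pair $(\phi,Z)$ of finitely supported random variables is \emph{$\kappa$-expanding} if the following hold for all sets $S$ and $T$, where $\pi=\PP(Z\in T)$.
\begin{enumerate}
\item[(E1)] $\PP\big(1_S(\phi)\neq1_T(Z)\big)\geq\kappa\min\{\pi,1-\pi\}$.
\item[(E2)] If $\PP(Z\notin T\mid\phi\in S)\leq\kappa$, then $\kappa\,\PP(\phi\in S)\log(1/\pi)\leq\pi$.
\end{enumerate}
Let $f=f(\phi)$ and $g=g(Z)$ be real, and let $g_0$ be a median of $g$. Integrating (E1) over the level sets of $f$ and $g$ gives
\begin{equation}\label{poincare}
\E|g-g_0|\leq\kappa^{-1}\E|g-f|.
\end{equation}

\begin{Lemma}\label{sdpi}
If $H(1_S(\phi)\mid Z)\geq\epsilon H(1_S(\phi))$ for every $S$, then $(\phi,Z)$ is $\kappa$-expanding for some $\kappa=\kappa(\epsilon)$.
\end{Lemma}

\begin{proof}
Let $H_2$ be the binary entropy function. Since $H_2(t)$ is comparable to $t\log(1/t)$ for $t\leq1/2$, there is $\kappa_0\in(0,1/2)$ with $H_2(\kappa_0t)\leq\frac\epsilon2H_2(t)$ in this range. Write $t=\PP(\phi\in S)$, and let $\theta$ be the probability in (E1). Then $H_2(\theta)\geq H(1_S\mid Z)\geq\epsilon H_2(t)$, so $\theta\geq\kappa_0\min\{t,1-t\}$. As $|t-\pi|\leq\theta$, this gives (E1).

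In (E2) we may take $\kappa\leq\kappa_0$ and assume that $\pi\leq1/16$. Then $t\leq2\pi$, and
\[
\epsilon H_2(t)\leq H(1_S1_T\mid1_T)+H(1_S(1-1_T))\leq\pi+H_2(\kappa_0t).
\]
Hence $2\pi/\epsilon\geq H_2(t)\geq t\log(1/t)\geq\frac12t\log(1/\pi)$.
\end{proof}

The next lemma says that expansion forces most of the conditional laws of $y$ to have similar size and position.

\begin{Lemma}\label{localise}
For all $\kappa,\theta>0$ there is $C=C(\kappa,\theta)$ with the following property. Let $(\phi,y)$ be $\kappa$-expanding, with $y\in K$ and $\PP(y\mid\phi)\leq1/C$ always. Let $y'$ be a conditionally independent copy of $y$ given $\phi$. Suppose that a place $v$, a real function $\sigma=\sigma(\phi)$ and a positive number $L\geq\iota_v$ satisfy
\[
\E\Big[\big|\log|y-y'|_v-\sigma\big|\,1_{y\neq y'}\Big]\leq L.
\]
Then there are $y_0\in K$ and $\sigma_0\in\mathbb R$ such that, with $\Lambda(y)=(\log|y-y_0|_v-\sigma_0)_+$,
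\[
\E\Lambda(y)\leq CL\qquad\text{and}\qquad\PP(|\sigma-\sigma_0|>CL)\leq\theta.
\]
\end{Lemma}

\begin{proof}
We drop the subscript $v$. Let $b\in(0,1/2)$ be small in terms of $\kappa$ and $\theta$. Let $r=e^{\sigma_0}$ be the least radius of a closed ball which is centred in the support of $y$ and has probability at least $b$, and let $y_0$ be its centre. Taking $C>1/b$ ensures that $r>0$.

For $R\geq0$ the set $T=\{\Lambda>R\}$ has probability at most $1-b$. Put $t=\PP(y\in T\mid\phi)$. By (E1) with $S=\{t>1/2\}$,
\[
\PP(y\in T,\ y'\notin T)=\E\,t(1-t)\geq\tfrac12\E\min\{t,1-t\}\geq\tfrac12\kappa b\,\PP(y\in T).
\]
Integrating over $R$ gives
\begin{equation}\label{gap}
\E(\Lambda(y)-\Lambda(y'))_+\geq\tfrac12\kappa b\,\E\Lambda(y).
\end{equation}

Take $k$ conditionally independent copies $y_1,\dots,y_k$, and write $\Lambda_i=\Lambda(y_i)$. Suppose that they are distinct, and let $\zeta$ be the maximum of $\big|\log|y_i-y_j|-\sigma\big|$ over $i\neq j$. Put $\sigma_1=(\sigma-\sigma_0)_+$. If $\Lambda_1$ is the smallest of the $\Lambda_i$, then the triangle inequality gives, for $i\geq2$,
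\[
\max\{\Lambda_1,\sigma_1-\zeta-\iota\}\leq\Lambda_i\leq\max\{\Lambda_1,\sigma_1+\zeta\}+\iota.
\]
Hence $\sum_{i,j}(\Lambda_i-\Lambda_j)_+\leq\sum_i\Lambda_i+2k^2(\zeta+\iota)$. If the copies are not distinct, the left side is still at most $k\sum_i\Lambda_i$. This happens with probability at most $k^2/C$, even given $\phi$ and any one $y_i$. So, for $C\geq k^3$,
\[
\E(\Lambda(y)-\Lambda(y'))_+\leq\frac{2}{k-1}\E\Lambda(y)+O(k^2L).
\]
Choosing $k$ large and comparing with \eqref{gap} gives $\E\Lambda(y)\ll_{\kappa,\theta}L$. Since $\log|y-y'|-\sigma_0\leq\Lambda(y)+\Lambda(y')+\iota$, it follows that $\E(\sigma-\sigma_0)_+\ll_{\kappa,\theta}L$. Thus $\PP(\sigma>\sigma_0+CL)\leq\theta/2$ for large $C$.

For the lower tail, first discard those $\phi$ for which the conditional mean of the quantity in the hypothesis exceeds $4L/\theta$. They have probability at most $\theta/4$. Let $S$ be the set of remaining $\phi$ with $\sigma<\sigma_0-CL$, and put $r'=2^{-\iota}r$. If $C$ is large, then $\PP(|y-y'|\geq r'\mid\phi)\leq\kappa$ on $S$. So, for each $\phi\in S$, some open ball of radius $r'$ centred in the support has conditional probability at least $1-\kappa$.

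Choose a maximal subset $\{z_i\}$ of the support with mutual distances at least $r'$, and let $T_i$ be the open ball of radius $r$ about $z_i$. Each of the balls just found lies in some $T_i$. Each $T_i$ has probability less than $b$, by the minimality of $r$, and no point lies in more than $25$ of them. Partition $S$ accordingly and apply (E2) to each part. This gives $\PP(\phi\in S)\leq25/(\kappa\log(1/b))$, which is at most $\theta/4$ for small $b$.
\end{proof}

\section{Proof of Theorem \ref{entropy}}\label{sec:entropy}

Put $(a,c)=(p,x)$ in case (I) and $(a,c)=(x,p)$ in case (II), and let $Z=(a,y)$. In both cases we must bound $H(c\mid Z)$. If the theorem is false, there are $\epsilon\in(0,1)$ and a sequence of examples with $N\to\infty$ and $H(c\mid Z)\geq4\epsilon\log N$. In this section implied constants may depend on $\epsilon$, and $o(1)$ refers to this sequence.

An example is governed by finitely many polynomial equations and inequations over $\Q$ in the elements of $A$ and the coefficients $\alpha,\beta$. By the Nullstellensatz, we may assume that all of these numbers lie in a number field $K\ni\sqrt{-1}$, which depends on $N$.

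\subsection{An extremal configuration}

Call the members of the families $\Phi_p$ \emph{states}, treating repeated maps as different states. Consider pairs $(A',U)$, where $A'\subseteq A$ has at least two elements and $U$ is a partition of the states into blocks. In case (I) we require that states in the same block have the same pole. We also write $U$ for the block containing $\phi$. Choose the pair which maximises
\[
\Psi(A',U)=H(c\mid Z,U)-\epsilon H(\phi\mid U)-\epsilon\log|A'|,
\]
the entropies being computed with $A'$ in place of $A$. Rename $A'$ as $A$, put $n=|A|$, and adopt the notation of Section \ref{sec:cells}. There are at most $N^2$ states, so the original set with the coarsest permitted partition has $\Psi\geq\epsilon\log N$. Therefore
\begin{equation}\label{large}
H(c\mid Z,U)\geq\epsilon\log N,\qquad n\geq N^\epsilon.
\end{equation}

Suppose that we split a block $u$ using a set $S$. Then $H(c\mid Z,U)$ falls by at most $\PP(u)H(1_S\mid Z,U=u)$, while $H(\phi\mid U)$ falls by exactly $\PP(u)H(1_S\mid U=u)$. By maximality and Lemma \ref{sdpi}, the pair $(\phi,Z)$ is $\kappa$-expanding conditionally on each block, with $\kappa\gg1$.

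We record two consequences of \eqref{local}. In case (I), if $y'=\phi(x')$ with $x'\in A\setminus\{a,x\}$, then
\begin{equation}\label{caseI}
\log|y-y'|_v=\sigma_v(\phi)+w_v(x,a)+w_v(x',a)-w_v(x,x'),\qquad\sigma_v(\phi):=\log|\alpha|_v-2s_v(a).
\end{equation}
In case (II),
\begin{equation}\label{caseII}
\tau_v(Z):=\log|y|_v+s_v(a)=\sigma_v(\phi)+w_v(a,c),\qquad\sigma_v(\phi):=\log|\alpha|_v-s_v(c).
\end{equation}

\subsection{Small cells}

\begin{Lemma}\label{trigger}
For each place $v$ there are non-negative functions $\Lambda_1(Z,U)$, $\Lambda_2(\phi)$ and $\Lambda_3(x)$, each of mean $O(W_v)$, and a set $\mathcal B$ of states with $\PP(\phi\in\mathcal B\mid p)\leq\epsilon/2$, such that
\[
w_v(a,c)\leq\Lambda_1+\Lambda_2+\Lambda_3\qquad\text{whenever }\phi\notin\mathcal B.
\]
\end{Lemma}

\begin{proof}
We may assume that $W_v>0$, and we define the functions block by block. In case (II), let $\sigma_0$ be a median of $\tau_v$ in the block. Take $\Lambda_1=|\tau_v-\sigma_0|$, $\Lambda_2=|\sigma_v-\sigma_0|$, $\Lambda_3=0$ and $\mathcal B=\emptyset$. The claim follows from \eqref{caseII} and \eqref{poincare}.

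In case (I) the block determines $a$. By \eqref{caseI}, Lemma \ref{localise} applies with $\theta=\epsilon/2$ and $L=2\bar w_v(a)+2W_v+\iota_v$. The mean of $L$ over the blocks is $O(W_v)$. Let $\mathcal B$ consist of the states with $\sigma_v<\sigma_0-CL$. For any other state, \eqref{caseI} gives
\[
w_v(x,a)\leq\Lambda(y)+\Lambda(y')+(C+1)L+w_v(x,x').
\]
Averaging over $x'\in A\setminus\{a,x\}$, we may take $\Lambda_1=\Lambda(y)$, $\Lambda_2=2\E[\Lambda(y)\mid\phi]+(C+1)L$ and $\Lambda_3=2\bar w_v(x)$.
\end{proof}

Define a weighted overlap by
\[
w_v^*(z,z')=\int_v1_D(z)1_D(z')\log\frac e{\nu(D)},
\]
and form $\bar w_v^*$, $W_v^*$, $w^*$, $\bar w^*$ and $W^*$ from it as before. Let $w_v^{<\delta}$ be the part of $w_v$ coming from cells with $\nu(D)<\delta$. Then $w_v^{<\delta}\leq w_v^*/\log(1/\delta)$ for $0<\delta<1$. So the next lemma shows that small cells carry little of the total overlap.

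\begin{Lemma}\label{tail}
We have $W^*\ll W$.
\end{Lemma}

\begin{proof}
Let $\psi$ be the random variable $-\log\PP(c\mid Z,U)+\epsilon\log\PP(\phi\mid U)$ minus its mean. For $D\subseteq A$ with $|D|\geq2$, let $\mathcal E_D$ be the event $a,c\in D$, and put
\[
t_D=\PP(c\in D\mid Z,U),\qquad\ell(D)=\E\big[1_D(a)\,t_D\log(1/t_D)\big].
\]
Conditioning on $\mathcal E_D$ gives the experiment with $D$ in place of $A$. It divides $\PP(c\mid Z,U)$ by $t_D$. By Gibbs' inequality, $H(\phi\mid U,\mathcal E_D)\leq-\E[\log\PP(\phi\mid U)\mid\mathcal E_D]$. So the inequality $\Psi(D,U)\leq\Psi(A,U)$ implies that
\begin{equation}\label{restrict}
\E[\psi1_{\mathcal E_D}]\leq\ell(D)-\epsilon\,\PP(\mathcal E_D)\log(1/\nu(D)).
\end{equation}

First take $D=A\setminus\{z\}$, for which $\ell(D)\leq\E(1-t_D)=1/n$. It follows that the numbers $\omega(z)=\E[\psi1_{z\in\{a,c\}}]+1/n$ are non-negative, and their sum is $1$. By \eqref{additive},
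\[
\E[\psi\,w(a,c)]=\sum_zs(z)\big(\omega(z)-1/n\big)\geq-\tfrac32W.
\]
Integrating \eqref{restrict} over all cells therefore gives
\begin{equation}\label{balance}
\epsilon\int\PP(\mathcal E_D)\log(1/\nu(D))\leq\int\ell(D)+\tfrac32W.
\end{equation}

Now let $D$ be a cell at $v$, and put $q=(|D|-1)/(n-1)\geq\nu(D)/2$. Use the bound $t\log(1/t)\leq1$ when $\dep D\leq3\Lambda_1$, and the bound $t\log(1/t)\leq q+t\log(1/q)$ otherwise. This gives
\[
\ell(D)\leq\PP(a\in D,\ \dep D\leq3\Lambda_1)+\PP(\mathcal E_D)+\PP(\mathcal E_D,\ \dep D>3\Lambda_1)\log(1/q).
\]
By \eqref{depth} and Lemma \ref{trigger}, the last probability is at most
\[
\tfrac\epsilon2\PP(\mathcal E_D)+q\,\PP(p\in D,\ \dep D\leq3\Lambda_2)+q\,\PP(x\in D,\ \dep D\leq3\Lambda_3).
\]
Since $q\log(1/q)\leq1$, the second part of \eqref{depth} and \eqref{Wv} yield
\[
\int_v\ell(D)\leq\frac\epsilon2\int_v\PP(\mathcal E_D)\log(1/\nu(D))+O(W_v).
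\]
Sum over $v$ and substitute into \eqref{balance}.
\end{proof}

\subsection{Equidistribution}

Call $z\in A$ \emph{regular} if $\bar w^*(z)\leq C_1W$. By Lemma \ref{tail} we can fix $C_1\ll1$ such that, with probability at least $1-\epsilon/10$, both $a$ and $c$ are regular and $w^*(a,c)\leq C_1W$. Put $\delta_N=1/\log N$. For a probability measure $\lambda$ on $A$, define
\[
\Delta_v(\lambda)=\int_v1_{\nu(D)\geq\delta_N}(\lambda(D)-\nu(D))^2+\sum_{z\neq z'}\lambda(z)\lambda(z')w_v^{<\delta_N}(z,z').
\]

\begin{Lemma}\label{equi}
If $\lambda$ is supported on regular points, then
\[
\sum_v\Delta_v(\lambda)\ll W\left(\frac1{\log\log N}+\|\lambda\|_2^2\log N\right).
\]
\end{Lemma}

\begin{proof}
Let $\rho=\lambda-\nu$. By \eqref{additive} and the bound $s\geq-W$,
\[
\sum_{z\neq z'}\rho(z)\rho(z')w(z,z')=-2\sum_z\rho(z)^2s(z)\leq2W\|\lambda\|_2^2.
\]
Split $w$ according to whether $\nu(D)\geq\delta_N$. The large cells containing $z$ have total measure at most $2\bar w(z)/\delta_N$. We restore the diagonal terms for the large cells and expand the product for the small cells. This gives
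\[
\sum_v\Delta_v(\lambda)\leq2W\|\lambda\|_2^2+\frac2{\delta_N}\sum_z\rho(z)^2\bar w(z)+\frac{2}{\log(1/\delta_N)}\sum_z\lambda(z)\bar w^*(z).
\]
Now use regularity, together with $\rho(z)^2\leq\lambda(z)^2+n^{-2}$ and $1/n\leq\|\lambda\|_2^2$.
\end{proof}

Define the centred overlap and its total size by
\[
\tilde w_v(z,z')=w_v(z,z')-\bar w_v(z)-\bar w_v(z')+W_v,\qquad\mathcal H(z,z')=\sum_v|\tilde w_v(z,z')|.
\]
We first show that $\mathcal H$ is usually large. The contradiction will come from finding pairs on which it must also be small.

\begin{Lemma}\label{spread}
There is an absolute constant $c_1>0$ such that only $o(n^2)$ pairs of distinct regular points satisfy $\mathcal H(z,z')<c_1W$.
\end{Lemma}

\begin{proof}
Otherwise, along a subsequence, convexity gives distinct points $a_1,a_2,a_3$ and a set $F$ of $\gg n$ other regular points with $\mathcal H(a_i,z)<c_1W$ for all $i$ and all $z\in F$. Let $\xi$ be the M\"obius map sending $a_1,a_2,a_3$ to $0,1,\infty$. For $z,z'\in F$, both $\xi(z)/\xi(z')$ and $(1-\xi(z))/(1-\xi(z'))$ have the form
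\[
\frac{(z-a_i)(z'-a_3)}{(z-a_3)(z'-a_i)}.
\]
By \eqref{local} they have height at most $2c_1W$. Lemma \ref{three} gives $1+h(\xi(z))\ll c_1W$ on $F$, with an absolute constant. Let $w'$ be the total overlap formed with the base points which are standard in the coordinate $\xi$. For distinct $z,z'\in F$,
\begin{equation}\label{wprime}
w'(z,z')\leq h(\xi(z))+h(\xi(z'))+1\ll c_1W.
\end{equation}

On the other hand, let $\lambda$ be uniform on $F$, and consider a wall with original cell $D$. Whichever side is its new cell, two independent $\lambda$-random points are distinct and both lie there with probability at least
\[
\min\{\lambda(D),1-\lambda(D)\}^2-\frac1{|F|}\geq\frac{\nu(D)^2}{18}-(\lambda(D)-\nu(D))^2-\frac1{|F|},
\]
where we used \eqref{centre}. Integrate over the cells with $\nu(D)\geq\delta_N$, which have total measure at most $2W/\delta_N^2$. By Lemmas \ref{tail} and \ref{equi}, the mean of $w'$ on $F$ is at least $W/18-o(W)$. This contradicts \eqref{wprime} if $c_1$ is small.
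\end{proof}

\subsection{An expanding subgraph}

View each outcome $(\phi,x)$ as an edge joining the state $\phi$ to the \emph{observation} $Z$. Call the edge \emph{good} if $a$ and $c$ are regular and
\[
w^*(a,c)\leq C_1W,\qquad\mathcal H(a,c)\geq c_1W,\qquad\PP(c\mid Z,U)\leq N^{-\epsilon/2}.
\]
We have $\PP\big(\PP(c\mid Z,U)<e^{-t}/n\big)\leq e^{-t}$ for $t\geq0$. So \eqref{large} shows that the last condition holds with probability at least $\epsilon/2-o(1)$. By Lemma \ref{spread} and the choice of $C_1$, there is a block in which good edges have conditional probability at least $\epsilon/4$. We condition on this block.

For a set $V$ of vertices, that is, of states and observations, let $\vol(V)$ be the sum of their probabilities. Let $e(V)$ be the probability of the good edges inside $V$. Put $\eta=\epsilon/10$, and choose $V$ to maximise $e(V)/\vol(V)^{1+\eta}$. The set of all vertices has volume $2$, and every state has probability at least $N^{-2}$. Hence
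\begin{equation}\label{dense}
e(V)/\vol(V)\geq\tfrac\epsilon{16}N^{-2\eta}.
\end{equation}
By maximality, every $V'\subseteq V$ satisfies
\begin{equation}\label{maximal}
e(V')/e(V)\leq\big(\vol(V')/\vol(V)\big)^{1+\eta}.
\end{equation}
Taking $V'=V\setminus\{u\}$, we see that the good edges inside $V$ at any vertex $u\in V$ have probability at least $e(V)\vol(u)/\vol(V)$.

\emph{From now on, all probabilities are conditioned on the edge being good and inside $V$.} The functions $w_v$, $\bar w_v$, $W_v$ and $\nu$ are unchanged. For large $N$, the last observation, \eqref{dense} and \eqref{maximal} give the following.
\begin{enumerate}
\item[(G1)] Every state in $V$ has probability at least $N^{-3}$.
\item[(G2)] We always have $\PP(x\mid\phi)\leq N^{-\epsilon/4}$ and $\PP(c\mid Z)\leq N^{-\epsilon/4}$.
\item[(G3)] For all $S$ and $T$, we have $\PP(\phi\in S,\ Z\in T)\leq\big(\PP(\phi\in S)+\PP(Z\in T)\big)^{1+\eta}$.
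\end{enumerate}

The pair $(\phi,Z)$ is again $\kappa$-expanding with $\kappa\gg1$. Indeed, (E2) follows from (G3). For (E1), take $S,T\subseteq V$, let $t=\vol(S\cup T)/\vol(V)$, and let $\theta=\PP(1_S\neq1_T)$. Applying \eqref{maximal} to $S\cup T$ and to its complement gives
\[
\theta\geq1-t^{1+\eta}-(1-t)^{1+\eta}\gg\min\{t,1-t\},
\]
and also $\PP(Z\in T)\leq t+\theta$ and $\PP(Z\notin T)\leq1-t+\theta$.

A \emph{step} of the random walk goes from a state to an observation and then to a state, each time using the conditional law. The next lemma says that the endpoints of long walks from $\phi$ do not reveal $c$.

\begin{Lemma}\label{walk}
For each integer $r\geq0$ there are $j\geq1$ and $\gamma>0$, depending only on $r$ and $\epsilon$, with the following property. Let $\Gamma_r=(\phi_1,\dots,\phi_r)$ be the endpoints of $r$ walks of $j$ steps from $\phi$, independent of each other and of $x$ given $\phi$. Then
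\[
\E\,\PP(c\mid Z,\Gamma_r)\ll_rN^{-\gamma}.
\]
\end{Lemma}

\begin{proof}
Let $u_0=\phi,u_1,u_2,\dots$ be the vertices visited by one walk, and put $\varrho_i(u)=\PP(u_i=u\mid u_0)/\PP(u_i=u)$. Fix $u_0$ and $M\geq1$, and let
\[
S=\{\varrho_i>M^{1-\eta/2}\},\qquad T=\{\varrho_{i+1}>M^{1-\eta/4}\}.
\]
By Markov's inequality, the stationary probabilities of these sets are at most $M^{-1+\eta/2}$ and $M^{-1+\eta/4}$ respectively. Splitting according to whether $u_i\in S$, and using (G3), we get
\[
\PP\big(\varrho_i(u_i)\leq M,\ u_{i+1}\in T\mid u_0\big)\leq M^{-\eta/4}+M\big(2M^{-1+\eta/2}\big)^{1+\eta}\leq5M^{-\eta/4}.
\]
By (G1) we have $\varrho_0\leq N^3$. Iterating, $\varrho_{2j}(u_{2j})\leq N^{3(1-\eta/4)^{2j}}$ outside an event of polynomially small probability. Choose $j$ with $3r(1-\eta/4)^{2j}\leq\epsilon/16$.

Consider the product law, under which $\phi_1,\dots,\phi_r$ are stationary and are independent of each other and of $(\phi,x)$. Outside an event of polynomially small probability, the true law of $(\phi,x,\Gamma_r)$ has density at most $N^{\epsilon/16}$ with respect to it. For each value of $(Z,\Gamma_r)$, at most $N^{\epsilon/8}$ values of $c$ satisfy $\PP(c\mid Z,\Gamma_r)>N^{-\epsilon/8}$. By (G2), this event has probability at most $N^{-\epsilon/8}$ under the product law. Its true probability is therefore polynomially small.
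\end{proof}

\subsection{Completion of the proof}

Let $\lambda_\phi$ be the law of $x$ given $\phi$, and let $\lambda^{(r)}$ be the law of $c$ given $(Z,\Gamma_r)$. These laws are supported on regular points, and $\E\|\lambda^{(r)}\|_2^2=\E\,\PP(c\mid Z,\Gamma_r)$. Use (G2) and Lemmas \ref{equi} and \ref{walk}. If $r_N\to\infty$ slowly enough, then
\[
\err_v:=\E\Delta_v(\lambda_\phi)+\sum_{r\leq r_N}\E\Delta_v(\lambda^{(r)})
\]
satisfies $\sum_v\err_v\leq\theta_NW$ for some positive $\theta_N\to0$. Put
\[
L_v=W_v^*+\E\big[w_v^*(a,c)+\bar w_v^*(a)+\bar w_v^*(c)\big]\geq\E|\tilde w_v(a,c)|.
\]
Since all edges are good, $\sum_vL_v\ll W$ and $\sum_v\E|\tilde w_v(a,c)|\geq c_1W$. So there is a place with
\[
0<L_v+\err_v/\theta_N\ll\E|\tilde w_v(a,c)|.
\]
Fix such a place $v=v(N)$, and put $L=L_v$ and $X=\tilde w_v(a,c)/L$. Then
\begin{equation}\label{place}
1\ll\E|X|\leq1,\qquad\err_v=o(L),\qquad L\gg\iota_v.
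\end{equation}

For fixed $\delta\in(0,1)$, let
\[
X_\delta=\frac1L\int_v1_{\nu(D)\geq\delta}\,(1_D(a)-\nu(D))(1_D(c)-\nu(D)).
\]
The cells involved have measure at most $2L/\delta^2$. By the definition of $L$,
\begin{equation}\label{approx}
|X_\delta|\leq2/\delta^2,\qquad\E|X-X_\delta|\leq1/\log(1/\delta)+o(1).
\end{equation}
In particular, $X$ is uniformly integrable as $N\to\infty$. The state $\phi$ determines $p$, and $Z$ determines $a$. Hence Cauchy--Schwarz and \eqref{place} give, for fixed $\delta$ and $r$,
\begin{equation}\label{centred}
\E\big|\E[X_\delta\mid\phi]\big|=o(1),\qquad\E\big|\E[X_\delta\mid Z,\Gamma_r]\big|=o(1).
\end{equation}

\begin{Lemma}\label{key}
There is a real function $Y=Y(\phi)$, tight as $N\to\infty$, such that for each fixed $\delta$,
\[
\E[X_\delta\tanh(Y+X)]=o(1).
\]
\end{Lemma}

This lemma finishes the proof. By \eqref{centred} we also have $\E[X_\delta\tanh Y]=o(1)$. Subtracting, using \eqref{approx} and letting $\delta\to0$, we obtain
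\[
\E\big[X\big(\tanh(Y+X)-\tanh Y\big)\big]=o(1).
\]
The integrand is non-negative, and it is bounded away from zero when $Y$ is bounded and $X$ is bounded away from zero. Thus $X\to0$ in probability. Uniform integrability gives $\E|X|\to0$, contradicting \eqref{place}.

\begin{proof}[Proof of Lemma \ref{key}]
In case (II), take $Y=(\sigma_v(\phi)+\bar w_v(c)-W_v-\sigma_0)/L$. By \eqref{caseII},
\[
Y+X=(\tau_v(Z)-\bar w_v(a)-\sigma_0)/L
\]
is a function of $Z$. Choose the constant $\sigma_0$ so that it has median zero. Then $Y$ is tight by \eqref{poincare}, and \eqref{centred} with $r=0$ gives the result.

Now consider case (I), where $a$ is fixed and $c=x$. We show that $Y+X$ can be recovered from $y$ and the conditional law of $y$ given $\phi$. We then show that the walks carry enough information about that law.

\emph{Step 1: the conditional potential.} Let $x'$ be a conditionally independent copy of $x$ given $\phi$, and put $y'=\phi(x')$. Let
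\[
\zeta=w_v(x,a)+w_v(x',a)-w_v(x,x')
\]
if $x\neq x'$, and $\zeta=0$ otherwise. For fixed $\delta$, the definition of $\Delta_v$ gives
\[
\E\big[w_v^{<\delta}(x,x')1_{x\neq x'}\big]\leq3\,\E\Delta_v(\lambda_\phi)+2\int_v1_{\nu(D)<\delta}\,\nu(D)^2\leq\frac{4L}{\log(1/\delta)}+o(L).
\]
The quantities $w_v^{<\delta}(x,a)$ and $\bar w_v^{<\delta}(x)$ have mean at most $L/\log(1/\delta)$. The cells with $\nu(D)\geq\delta$ contribute at most $2L/\delta^2$ to any overlap. So $\zeta/L$ is uniformly integrable.

By \eqref{place} and (G2), the contributions of the cells with $\nu(D)\geq\delta$ to $\E[w_v(x,x')1_{x\neq x'}\mid\phi,x]$ and to $\bar w_v(x)$ differ by $o(L)$ in mean. Letting $\delta\to0$, we find that
\begin{equation}\label{potential}
\E\big|\E[\zeta\mid\phi,x]-LX-f(\phi)\big|=o(L),\qquad f(\phi):=\bar w_v(a)-W_v+\E[w_v(x,a)\mid\phi].
\end{equation}
Note that $\E|f|\ll L$. Let $\sigma_0$ be a median of $\sigma_v(\phi)$. By \eqref{caseI} and Lemma \ref{localise}, the variable $(\sigma_v-\sigma_0)/L$ is tight.

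\emph{Step 2: a bounded kernel.} For $t\in\mathbb R$, define
\[
k_t(y,y')=\begin{cases}1_{|y-y'|_v\leq e^t}&\text{if }\iota_v=0,\\ \exp(-e^{-2t}|y-y'|_v^2)&\text{if }\iota_v=1.\end{cases}
\]
Each $k_t$ is an average of functions $\chi(y)\overline{\chi(y')}$ with $|\chi|=1$. To see this, assign random signs to the balls of radius $e^t$ in the first case, and use the Fourier transform of the Gaussian in the second. For a fixed $M\geq1$, put
\[
k(y,y')=M-\frac1L\int_{\sigma_0-ML}^{\sigma_0+ML}k_t(y,y')\,dt,\qquad\Theta=\E[k(y,y')\mid\phi,y].
\]
Then $|k|\leq M$, and $k$ is a $1$-Lipschitz function of $u=(\log|y-y'|_v-\sigma_0)/L$. On $|u|\leq M/2$ it equals $u+\gamma_0\iota_v/L$, where $\gamma_0$ is an absolute constant, up to an error which tends to zero uniformly as $M\to\infty$. Here we used $L\gg\iota_v$. Set
\[
Y=(\sigma_v(\phi)-\sigma_0+f(\phi)+\gamma_0\iota_v)/L,
\]
which is tight.

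If $x\neq x'$, then $u=(\sigma_v-\sigma_0+\zeta)/L$. When $|\sigma_v-\sigma_0|\leq ML/4$, the values $|u|>M/2$ require $|\zeta|>ML/4$. They cause an error of $O(\E[|\zeta|1_{|\zeta|>ML/4}]/L)$ in mean. The event $x=x'$ is negligible by (G2). So \eqref{potential}, tightness and uniform integrability give
\[
\lim_{M\to\infty}\limsup_{N\to\infty}\E\min\{1,|\Theta-Y-X|\}=0.
\]
It therefore suffices to prove that $\E[X_\delta\tanh\Theta]=o(1)$ for fixed $M$ and $\delta$. By Weierstrass' theorem on $[-M,M]$, it suffices to prove that $\E[X_\delta\Theta^r]=o(1)$ for each fixed $r\geq0$.

\emph{Step 3: the walk.} Define an operator by $(\mathcal A\chi)(\phi)=\E[\chi(y)\mid\phi]$. Then $\mathcal P=\mathcal A\mathcal A^*$ is the transition operator of one step, and it is positive semidefinite. By the representation of $k_t$, we need only show that
\begin{equation}\label{moments}
\E\Big[g\prod_{i=1}^r\mathcal A\chi_i\Big]=o(1),\qquad\text{where }g(\phi)=\E[X_\delta\chi_0(y)\mid\phi],
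\end{equation}
uniformly over functions $\chi_0,\dots,\chi_r$ bounded by $1$. Let $j$ be as in Lemma \ref{walk}. Uniformly over functions $F_1,\dots,F_r$ of the state which are bounded by $1$, \eqref{centred} gives
\begin{equation}\label{smooth}
\E\Big[g\prod_{i=1}^r\mathcal P^jF_i\Big]=\E\Big[X_\delta\chi_0(y)\prod_{i=1}^rF_i(\phi_i)\Big]=o(1).
\end{equation}

Suppose that $G$ is bounded and that $\E[G\,\mathcal P^jF]=o(1)$ uniformly over $|F|\leq1$. Taking $F$ proportional to $\overline G$ shows that $\langle\mathcal P^jG,G\rangle=o(1)$. H\"older's inequality for the spectral measure then gives
\[
\|\mathcal A^*G\|_2^2=\langle\mathcal PG,G\rangle\leq\langle\mathcal P^jG,G\rangle^{1/j}\|G\|_2^{2-2/j}=o(1).
\]
Hence $\E[G\,\mathcal A\chi]=o(1)$ uniformly over $|\chi|\leq1$. Applying this $r$ times, we replace the factors $\mathcal P^jF_i$ in \eqref{smooth} by $\mathcal A\chi_i$, one at a time. This proves \eqref{moments}, and with it Lemma \ref{key} and Theorem \ref{entropy}.
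\end{proof}

\section{Shadows of Cartesian Products}\label{sec:shadows}

Let $P=A\times B$ and $N=|P|^2$, and fix $\epsilon>0$. We prove the bounds with $O(\epsilon)$ in place of $\epsilon$, which is enough. Project a longest row or column onto $l$ from a point of $P$ lying neither on it nor on $l$. This shows that $|\Sh(P,l)|\geq\max\{|A|,|B|\}-1$, which suffices when $m\leq|P|^\epsilon$. So we may assume that $m$ is large, and $o(1)$ now refers to $m\to\infty$. Deleting an element from $A$ or $B$ if necessary, we may assume that the lines under consideration contain no row or column of $P$.

Let $l$ be non-horizontal. Call a quadruple $(a,b,c,d)\in A\times B\times A\times B$ \emph{admissible} if $a\neq c$, $b\neq d$ and $(a,b)\notin l$. All but $o(|P|^2)$ quadruples are admissible. For such a quadruple, let $z$ be the point, possibly at infinity, where the line through $(a,b)$ and $(c,d)$ meets $l$.

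\begin{Lemma}\label{reduce}
Let $\mathcal G$ be a set of at least $|P|^2/3$ admissible quadruples. Suppose that each triple $(a,c,z)$ arises from at most $k$ members of $\mathcal G$. Then, for some $a\in A$, the admissible quadruples with first entry $a$ give at least $|A||B|^2/(4kN^\epsilon)$ points $z$.
\end{Lemma}

\begin{proof}
For fixed $a,b,d$, the map $c\mapsto z$ is the projection of the row $y=d$ onto $l$ from the point $(a,b)$. It is therefore a M\"obius map. It sends $c=a$ to the point where $l$ meets the line $x=a$, and this point does not depend on $b$ or $d$. For each $a$, choose a projective coordinate on $l$ in which this point is $\infty$. The maps then form a family $\Phi_a$ as in Theorem \ref{entropy}, and each admissible quadruple has probability at least $|P|^{-2}$.

By part (I) of that theorem, $H(c\mid a,z)=o(\log N)$. By Markov's inequality, at least $|P|^2/4$ members of $\mathcal G$ satisfy $\PP(c\mid a,z)\geq N^{-\epsilon}$. Among these, each pair $(a,z)$ occurs with at most $N^\epsilon$ values of $c$, and so at most $kN^\epsilon$ times. Now apply the pigeonhole principle to $a$.
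\end{proof}

\subsection{Proof of Theorem \ref{expander} and Theorem \ref{shadows}(ii)}

After a translation, $l_1$ and $l_2$ are the coordinate axes and $0\notin A\cup B$. Write $r=c/a$ and $\rho=d/b$. The intercept on the $y$-axis is
\[
z=\frac{ad-bc}{a-c}=\frac{b(\rho-r)}{1-r}.
\]
Partition each of $A/A$ and $B/B$ into $O(\log N)$ dyadic classes according to the number of representations. For a uniformly random quadruple, let $R$ and $R'$ be the classes of $r$ and $\rho$ respectively. Exchanging the axes if necessary, we may assume that $|R|\geq|R'|$ with probability at least $1/2$. When $A=B$ this holds without any exchange.

Fix classes with $|R|\geq|R'|$. Let $\PP_0$ be the law under which $r\in R$ and $\rho\in R'$ are uniform and independent, and $b$ is uniform subject to $b,b\rho\in B$. The true conditional law of $(r,\rho,b)$ has density at most $4$ with respect to $\PP_0$. Call an outcome \emph{bad} if $r\neq\rho$ and
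\[
\PP_0\big(\rho\mid r,\ b(\rho-r)\big)<N^{-\epsilon}.
\]
We claim that bad outcomes have probability $o(1)$, uniformly in the classes.

Take any $R''\subseteq R$ with $|R''|=|R'|$. We may assume that $R'\cup R''$ has at least two elements, and we apply Theorem \ref{entropy}(II) to this set. For $\rho\in R'$, let $\Phi_\rho$ consist of the maps $x\mapsto1/(b(\rho-x))$ with $b,b\rho\in B$. For any other pole, use a single arbitrary map with $\beta=0$.

The extra poles can only lower the conditional probability of $\rho$. Also, the law $\PP_0(\,\cdot\mid r\in R'')$, restricted to $r\neq\rho$, has density at most $4$ with respect to this experiment. So Markov's inequality gives $\PP_0(\text{bad}\mid r\in R'')=o(1)$. Averaging over $R''$ proves the claim.

The event $r=\rho$ has probability at most $1/|B|$. Let $\mathcal G$ consist of the admissible quadruples which have $|R|\geq|R'|$ and $r\neq\rho$, and are not bad. Then $|\mathcal G|\geq(1/2-o(1))|P|^2$. A triple $(a,c,z)$ determines $r$ and $b(\rho-r)$. For each class $R'$ this leaves at most $N^\epsilon$ values of $\rho$, and each of them determines $(b,d)$. So Lemma \ref{reduce} applies with $k=O(N^\epsilon\log N)$. It gives an $a\in A$ with
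\[
\left|\left\{\frac{ad-bc}{a-c}: b,d\in B,\ c\in A\setminus\{a\}\right\}\right|\gg_\epsilon|A||B|^2N^{-3\epsilon}.
\]
This proves Theorem \ref{shadows}(ii), and the case $A=B$ is Theorem \ref{expander}. \qed

\subsection{Proof of Theorem \ref{shadows}(i) and (iii)}

We use the complex Szemer\'edi--Trotter theorem \cite{To,Za}, which states that $u$ points and $u'$ lines in $\C^2$ have $O((uu')^{2/3}+u+u')$ incidences. In particular, for $2\leq j\leq|B|$, there are $O(|B|^4/j^3)$ lines containing at least $j$ points of $B\times B$.

For (i), assume by symmetry that $|A|\geq|B|$, and let $l$ be the line $y=sx+t$ with $s\neq0$. Given $(a,c)$, the point $z$ determines the ratio $(d-sc-t)/(b-sa-t)$. Equivalently, it determines the line joining $(b,d)$ to the point $(sa+t,sc+t)$. There are $|A|^2$ points of the latter kind. Summing over dyadic $j$ with $k\leq j\leq|B|$, the number of quadruples for which this line contains more than $k$ points of $B\times B$ is
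\[
\ll\sum_jj\left(\frac{|A|^{4/3}|B|^{8/3}}{j^2}+|A|^2+\frac{|B|^4}{j^3}\right)\ll|P|^2\left(\frac1k+\frac1{|B|}\right).
\]
So Lemma \ref{reduce} applies with $k$ a large constant. It gives $\gg|A||B|^2N^{-\epsilon}=m|P|^{1-2\epsilon}$ points $z$, at most one of which is at infinity.

For (iii), by (i), symmetry and translation, we may assume that $l$ is the $y$-axis. Given $(a,c,z)$, the point $(b,d)$ lies on a fixed line of slope $c/a$. Each slope arises from at most $|A|$ pairs $(a,c)$. So the number of quadruples for which this line contains more than $k$ points of $B\times B$ is $O(|A||B|^4/k^2)$. Lemma \ref{reduce} applies with $k$ a large constant multiple of $\max\{1,|B||A|^{-1/2}\}$, and gives
\[
|\Sh(P,l)|\gg|P|\min\{|B|,|A|^{1/2}\}N^{-\epsilon}\geq m^{1/2}|P|^{1-2\epsilon}.
\]

Finally, $A\times A$ has shadows of equal size on the lines $x=t$ and $y=t$. The last assertion of Theorem \ref{shadows} therefore follows from (i) and (ii). \qed

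\end{document}
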